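# Ordinary representations for U(n) without genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an irreducible Galois representation which is automorphic for a definite unitary group and upper triangular above a totally split prime $p$. We determine the largest subrepresentation of the $\rho$-eigenspace of completed cohomology that is built from subquotients of principal series. It has finite length, and it is a sum of copies of a representation depending only on the restrictions of $\rho$ above $p$. We make no genericity, splitting or residual hypothesis. In the non-generic case the answer is larger than the recipe of Breuil and Herzig suggests.

## 1. Introduction

For $\mathrm{GL}_2(\mathbf Q_p)$, the $p$-adic local Langlands correspondence describes the Hecke eigenspaces of completed cohomology [Eme3]. In higher rank, Breuil and Herzig [BH1] proposed to begin with the *ordinary part* of an eigenspace. This is the largest closed subrepresentation whose irreducible subquotients all occur in unitary principal series.

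They conjectured a description of it when the local Galois representations are upper triangular and *generic*, meaning that no ratio of two diagonal characters is trivial or cyclotomic. This excludes, for example, the symmetric powers of a Tate curve. There the relevant principal series are reducible, and [BH1] makes no prediction. The purpose of this paper is to determine the ordinary part with no genericity assumption.

### Results

Let $F/F^+$ be a CM extension with $p$ totally split in $F$. Let $\mathbf G$ be a definite unitary group in $n$ variables attached to $F/F^+$. To have base change available, we assume either that $n=3$, or, as in [BH1], that $F/F^+$ is unramified and $\mathbf G$ is quasi-split at all finite places. Fix a tame level $K^p$, and write $\widehat H=\widehat H^0(K^p)_L$ for the completed cohomology. It is a representation of $G=\prod_{v\mid p}\mathrm{GL}_n(\mathbf Q_p)$.

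Let $\rho:\mathrm{Gal}(\overline F/F)\to\mathrm{GL}_n(L)$ be absolutely irreducible and automorphic of tame level $K^p$, with Hecke eigensystem $\lambda$. Write $\rho_p=(\rho_v)_{v\mid p}$. The classical multiplicity of $\rho$ is
$$d=\sum_{\rho_\pi\simeq\rho}m(\pi)\dim(\pi^{\infty,p})^{K^p}\geq1 .$$

**Theorem A.** *Suppose that every $\rho_v$ is upper triangular. There is a finite length representation $\Pi(\rho_p)^{\rm ord}$ of $G$, depending only on $\rho_p$, such that*
$$\widehat H^{\lambda,\rm ord}\simeq\big(\Pi(\rho_p)^{\rm ord}\big)^{\oplus d}.$$
*If every $\rho_v$ is generic, then $\Pi(\rho_p)^{\rm ord}$ is the completed tensor product of the representations of Breuil and Herzig, twisted by $\varepsilon^{n-1}\circ\det$.*

We need some terminology to describe $\Pi(\rho_p)^{\rm ord}$.

- The $n$ characters occurring in $\rho_v$ are distinct. We call them *letters*.
- A *word* $w$ is an ordering $(w_v(1),\dots,w_v(n))$ of the letters for each $v$. It is *stable* if it comes from a Galois-stable flag in each $\rho_v$.
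- A simple root $\alpha$ selects two consecutive letters of $w$, its *$\alpha$-pair*.
- A pair $(a,b)$ is *linked* if $a=b\varepsilon$. We write $\Delta(w)$ for the set of simple roots whose pair is linked.

Put $\chi_w=\bigotimes_{v,i}w_v(i)\varepsilon^{i-1}$. For $Q\subset\Delta(w)$ this character extends to the Levi subgroup attached to $Q$, and we set
$$X(w,Q)=\mathrm{Ind}_Q\chi_w\Big/\sum_{Q\subsetneq Q'\subset\Delta(w)}\mathrm{Ind}_{Q'}\chi_w,\qquad X(w)=X(w,\emptyset).$$
These are the constituents of the principal series of $\chi_w$. We call $X(w,Q)$ *degenerate* if $Q\neq\emptyset$.

**Theorem B.**
1. *The socle of $\Pi(\rho_p)^{\rm ord}$ is $\bigoplus_{w\text{ stable}}X(w)$, and all its constituents are of the form $X(w,Q)$.*
2. *$X(w)$ occurs if and only if $w$ is obtained from a stable word by disjoint transpositions of consecutive letters. It then occurs once.*
3. *If $w$ is stable and $\alpha\in\Delta(w)$, then $X(w,\{\alpha\})$ occurs exactly $1+n_\alpha$ times, where $n_\alpha$ is the number of simple roots adjacent to $\alpha$.*

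The recipe of [BH1], read in the Grothendieck group, would give multiplicity one in (3). So for $n\geq3$ it fails for *every* non-generic $\rho_p$ as in Theorem A. For instance, if $n=3$, $F^+=\mathbf Q$ and the monodromy has rank two, then both generalized Steinberg representations attached to maximal parabolic subgroups occur twice.

For generic $\rho_p$, Theorem A is the statement of [BH1, Conjecture 4.2.2]. Embeddings of the Breuil–Herzig representation were obtained in three earlier works:

- by Breuil and Herzig [BH1], under residual hypotheses;
- by Bergdall and Chojecki [BC], for $n=3$ under indecomposability hypotheses;
- by Breuil and Herzig [BH2], using [BHS], for generic crystalline $\rho_p$ under the Taylor–Wiles hypotheses.

For non-generic semistable $\rho_p$, locally analytic representations carrying $\mathcal L$-invariants are studied in [Din], [BD] and [He]. In particular, the extra constituent in (3) has a locally analytic counterpart in the work of Breuil and Ding [BD] on $\mathrm{GL}_3$.

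Our main representation-theoretic tool is the following homological form of Hauseux's theorem that certain chains of principal series do not exist [Hau2].

**Theorem C.** *Let $\Pi$ be an admissible unitary representation of $G$ whose higher ordinary parts vanish. Let $V\subset\Pi$ be the sum of the images of $\mathrm{Ind}_I\mathrm{Ord}_I\Pi$, for $I$ running over the sets of pairwise orthogonal simple roots. If $Y\subset\Pi$ has finite length with constituents of the form $X(w,Q)$, then all constituents of $Y/(Y\cap V)$ are degenerate.*

The Levi subgroups in Theorem C are products of copies of $\mathrm{GL}_1$ and $\mathrm{GL}_2$. Following [BD], we study the corresponding ordinary families with the correspondence for $\mathrm{GL}_2(\mathbf Q_p)$. A vanishing theorem then shows that $\widehat H^{\lambda,\rm ord}$ is determined by the way its socle and the constituents in (3) are glued together. These constituents can connect different stable flags. We therefore also prove that passing between companion points has scalar monodromy.

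We do not give a closed formula for the multiplicities of the remaining degenerate constituents. Nor do we prove that $\Pi(\rho_p)^{\rm ord}$ factors over the places $v$ in the non-generic case.

### Organization

Section 2 is local and proves Theorem C. Section 3 contains the vanishing theorem. Section 4 treats companion points. Theorems A and B are proved in Section 5.

### Notations

The field $L$ is a sufficiently large finite extension of $\mathbf Q_p$, with ring of integers $\mathcal O$. We enlarge it when taking eigenvectors. Put $\mathcal G=\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$. Uniformizers correspond to geometric Frobenius elements, and $\varepsilon=z|z|$ has Hodge–Tate weight $-1$.

Let $T\subset G$ be the diagonal torus and $\Delta$ the set of simple roots. For $I\subset\Delta$, let $G_I$ be the Levi subgroup, $H_I$ its derived group and $W_I$ its Weyl group, which acts on words by permuting positions. We write $\mathrm{Ind}_I$ for unnormalized continuous induction from the lower parabolic subgroup, and $\mathrm{Ind}_I^J$ for induction to $G_J$. The right adjoint $\mathrm{Ord}_I$ is Emerton's functor of ordinary parts [Eme2].

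We call $I$ *orthogonal* if its elements are pairwise orthogonal, and then put $s_I=\prod_{\gamma\in I}s_\gamma$. We write $\beta\sim\alpha$ for adjacent roots, and $[Y:X]$ for a Jordan–Hölder multiplicity.

## 2. Principal series and ordinary parts

In this section the letters may be any $n$ distinct unitary characters at each place. Everything applies equally to the Levi subgroups $G_I$, for which we write $X^I(w,Q)$ in place of $X(w,Q)$.

### 2.1. Constituents

For a unitary character $\chi$ of $T$, put $\Delta(\chi)=\{\alpha\in\Delta:\chi\circ\alpha^\vee=1\}$. Define $X(\chi,Q)$ for $Q\subset\Delta(\chi)$ as in the introduction. The case $Q=\Delta(\chi)$ of the next lemma is due to Abe and Herzig [AH], whose method we follow.

**Lemma 2.1.** *The $X(\chi,Q)$ are absolutely irreducible. The constituents of $\mathrm{Ind}_Q\chi$ are the $X(\chi,Q')$ with $Q'\supset Q$, each taken once.*

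*Proof.* The usual filtration by generalized Steinberg representations has these non-zero graded pieces. So it suffices to show that $\mathrm{Ind}_\emptyset\chi$ has length at most $2^{|\Delta(\chi)|}$. Its length is at most the number of constituents of $(\mathrm{Ind}_\emptyset\chi)^{\rm an}$ that admit a continuous invariant norm.

We use the description of these constituents by Orlik and Strauch (see [AH, §2]). Each is attached to a character $\chi'=\chi\gamma^{-1}$ and to a constituent of a smooth principal series of $G_J$. Here $\gamma$ is a sum of positive roots, $\chi'$ has the same infinitesimal character as $\chi$, and $J$ is the set of simple roots for which $d\chi'$ is dominant integral.

Such a constituent contains a vector on which the Hecke operator of any contracting central element $z\in G_J$ acts by $\chi'(z)$. An invariant norm therefore forces $|\gamma(z)|=1$, so $\gamma$ is a sum of roots of $J$. Comparing Casimir eigenvalues gives $\gamma=0$.

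For $\gamma=0$, let $\theta$ be the normalized inducing character of the smooth principal series. For a positive root $\beta$ of $G_J$, the valuation of $\theta(\beta^\vee(p))$ is $-\langle d\chi,\beta^\vee\rangle-\mathrm{ht}(\beta)$. Thus $\theta$ is regular, and its reducibility roots are exactly those in $\Delta(\chi)$. The smooth principal series then has length $2^{|\Delta(\chi)|}$. ∎

Let $\mathcal C$ (resp. $\mathcal C_I$) be the category of admissible unitary representations of finite length with constituents among the $X(w,Q)$ (resp. the $X^I(w,Q)$). We also use ind-objects of these categories. An object is *degenerate* if all its constituents are.

For $X$ irreducible, let $J_X$ be its injective envelope among ind-objects and put $\mathbf m_X=\mathrm{Hom}(-,J_X)$. This functor is exact and contravariant, and $\dim\mathbf m_X(Y)=[Y:X]$. We abbreviate it to $\mathbf m_w$ for $X=X(w)$, and to $\mathbf m_{w,\alpha}$ for $X=X(w,\{\alpha\})$.

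By [Gab], $\mathbf m=\bigoplus_X\mathbf m_X$ is an anti-equivalence from ind-objects to pseudocompact modules over $\mathcal A=\mathrm{End}(\bigoplus J_X)$. Let $\mathcal E$ be a set of irreducible objects, with idempotent $e\in\mathcal A$. Call $Y$ *$\mathcal E$-closed* if $\mathrm{Hom}(X,Y)=\mathrm{Ext}^1(X,Y)=0$ for all irreducible $X\notin\mathcal E$. Then, again by [Gab], $e\mathbf m$ is an anti-equivalence from $\mathcal E$-closed objects to pseudocompact $e\mathcal Ae$-modules.

### 2.2. Derived ordinary parts

Admissible unitary representations form an artinian abelian category. Dividing by a unit ball identifies it with the category of admissible smooth $\mathcal O$-torsion representations, modulo those killed by a power of $p$.

On all smooth $\mathcal O$-torsion representations, $\mathrm{Ind}_I$ has a right adjoint $\mathcal R_I$, which preserves injectives. By [HMS], its derived functors on admissible representations are Emerton's $H^k\mathrm{Ord}_I$. (By dévissage, it suffices to know this over the residue field.) These functors preserve admissibility [Eme2]. So do the functors $H^k(H_I,-)$, as one sees using the building. All of them therefore define $\delta$-functors on admissible unitary representations.

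Two letters are *inverted* if they appear in different orders in $w$ and $w'$. Let $\ell(w,w')$ be the number of inverted pairs. The next lemma is a case of the geometrical lemma of Hauseux and Heyer ([Hau1], [Hau3], [Hey]).

**Lemma 2.2.** *The representation $H^k\mathrm{Ord}_I\,X(w',Q')$ lies in $\mathcal C_I$ and is multiplicity free. It contains $X^I(w,Q)$ if and only if:*

1. *no two letters in the same $I$-block of $w$ are inverted, and $k=\ell(w,w')$;*
2. *$Q'$ is the set of $\alpha\in\Delta(w')$ whose pair is either inverted or a $Q$-pair of $w$.*

*Proof.* Let $N$ be the unipotent radical of the upper parabolic subgroup $P_I$. On admissible representations, $H^k\mathrm{Ord}_I$ is the limit under corestriction of the $H^k(N_0,-)$, for $N_0\subset N$ compact open [Eme2]. This limit is a $\delta$-functor on smooth $P_I$-representations. It satisfies Shapiro's lemma for compact induction, and it commutes with induction from parabolic subgroups of $G_I$. For the trivial representation of a $T$-stable unipotent group $N'$, it is $\prod_{\beta\subset N'}(\varepsilon\circ\beta)^{-1}$ in degree $\dim N'$, and zero in other degrees.

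Apply this to the Bruhat filtration of $\mathrm{Ind}_{Q'}\chi_{w'}$. The $P_I$-orbits are indexed by the words $w$ with no inversion inside an $I$-block, such that each $Q'$-pair of $w'$ is inverted or lies in one $I$-block. Let $Q_w\subset I$ be the set of roots carrying the pairs of the second kind. The orbit of $w$ contributes $\mathrm{Ind}^I_{Q_w}\chi_w$ in degree $\ell(w,w')$. Different orbits contribute different constituents, so the connecting maps vanish.

The Bruhat cell of $w$ is closed in the preimage of this orbit in the full flag variety, and it has the same stabilizer in $N$. Hence $\mathrm{Ind}_{Q'}\chi_{w'}\subset\mathrm{Ind}_\emptyset\chi_{w'}$ induces the inclusions $\mathrm{Ind}^I_{Q_w}\chi_w\subset\mathrm{Ind}^I_\emptyset\chi_w$. The lemma follows by descending induction on $Q'$. ∎

We record three complements.

- **(2a)** If the words of $Y\in\mathcal C$ lie in one $W_I$-orbit, then $\mathrm{Ord}_I$ is exact on subquotients of $Y$. Indeed, the words in $H^1\mathrm{Ord}_I$ lie in other orbits.
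- **(2b)** We have $\mathrm{Ord}_J\mathrm{Ind}_I=\mathrm{Ind}^J_{I\cap J}\mathrm{Ord}_{I\cap J}$, since only the open orbit contributes in degree zero.
- **(2c)** Let $\tau$ be a finite-dimensional representation of $T$ whose only character is $\chi_{w'}$. The $\chi_w$-part of $H^\bullet\mathrm{Ord}_\emptyset\mathrm{Ind}_\emptyset\tau$ lies in degree $\ell(w,w')$, and as a vector space it is functorially isomorphic to $\tau$ [Hau1].

**Lemma 2.3.**
1. *The space $H^k(H_Q,X^Q(w',Q'))$ is finite-dimensional, and $\chi_{w'}$ is the only character of $T$ that can occur in it.*
2. *Let $\emptyset\neq Q\subset\Delta(w)$, and let $J$ consist of $Q$ and the simple roots orthogonal to $Q$. Let $Y\in\mathcal C$ be such that $X^J(w,Q)$ does not occur in $(\mathrm{Ord}_JY)^{H_Q}$. Then*
$$[Y:X(w,Q)]\leq c\sum_{w',\ |Q'|<|Q|}[Y:X(w',Q')]$$
*with $c$ independent of $Y$. For $Q=\{\alpha\}$ we have more precisely*
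$$[Y:X(w,\{\alpha\})]\leq2[Y:X(w)]+\sum_{\beta\sim\alpha}[Y:X(ws_\beta)].\tag{2.1}$$
*The hypothesis on $Y$ holds if $Y$ has no non-zero degenerate subobject.*

*Proof.* For (1), descending induction on $Q'$ lets us replace $X^Q(w',Q')$ by $\mathrm{Ind}^Q_{Q'}\chi_{w'}$. Unipotent groups have no higher cohomology with trivial coefficients $\mathcal O/p^m$. So Shapiro's lemma gives $H^k(H_Q\cap G_{Q'},\chi_{w'})$. Now $H^\bullet(H_{Q'},L)$ is Lie algebra cohomology [CW], on which $T$ acts trivially, and (1) follows from the Hochschild–Serre spectral sequence. The same computation shows that $H^1$ of $\mathrm{SL}_2(\mathbf Q_p)$ with values in the completed Steinberg representation has dimension two.

For (2), put $\mathcal F=\mathrm{Ord}_J(-)^{H_Q}$. Since $\mathcal FX(w,Q)=X^J(w,Q)$, the long exact sequences give
$$[Y:X(w,Q)]\leq\sum_{X'}[Y:X']\,[R^1\mathcal FX':X^J(w,Q)].$$
There are two possible contributions for $X'=X(w',Q')$.

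The first is $H^1(H_Q,\mathrm{Ord}_JX')$. If $\mathrm{Ord}_JX'\neq0$, write it as $X_1\widehat\otimes X_2$, with $X_1$ a representation of the blocks of $Q$. The contribution is then $H^1(H_Q,X_1)\otimes X_2$. It vanishes if $X_1$ is a character, as $H_Q$ is perfect. By (1), it can contain $X^J(w,Q)$ only if $w'=w$ and $Q'\subsetneq Q$. When $Q=\{\alpha\}$ the multiplicity is at most two.

The second is $H^1\mathrm{Ord}_JX'$. Here $w'=ws_\beta$ with $\beta\notin J$, so $\beta$ is adjacent to some $\alpha\in Q$. The $\alpha$-pair of $w$ is no longer consecutive in $w'$. The $\beta$-pair of $w'$ is not linked, because the letters are distinct. So $|Q'|<|Q|$ by Lemma 2.2, and the multiplicity is one. This proves both inequalities.

Finally, $\mathrm{Ind}_J\mathcal FY$ is degenerate. If $Y$ has no non-zero degenerate subobject, then $\mathcal FY=0$ by adjunction. ∎

### 2.3. Proof of Theorem C

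Let $\mathcal P$ be the poset of orthogonal subsets of $\Delta$, including $\emptyset$. For a smooth representation $Y$ with injective resolution $J^\bullet$, let $\Phi(Y)$ be the homotopy colimit of the diagram $I\mapsto\mathrm{Ind}_I\mathcal R_IJ^\bullet$ on $\mathcal P$. It maps to $J^\bullet$, and we let $\Psi(Y)$ be the degree zero cohomology of the cone. There is a spectral sequence
$$\mathrm{colim}_j\big(I\mapsto\mathrm{Ind}_IH^k\mathrm{Ord}_IY\big)\Longrightarrow H^{k-j}\Phi(Y).$$
So $\Psi$ defines a half exact functor on admissible unitary representations, with a natural map $Y\to\Psi(Y)$.

By hypothesis $\Psi(\Pi)=\Pi/V$. Thus $Y\to\Pi/V$ factors through $\Psi(Y)$. It suffices to show that no $X(w)$ occurs in $\Psi(X')$ for $X'=X(w',Q')$.

Let $D\subset\Delta$ be the set of roots whose pair in $w$ is inverted, and put $\ell=\ell(w,w')$. Consider the dual of $\mathbf m_w(\mathrm{Ind}_IH^k\mathrm{Ord}_IX')$ as a diagram in $I$. By Lemma 2.2 it vanishes except for $k=\ell$ and one value of $Q'$. In that case it is a line when $I\cap D=\emptyset$, and zero otherwise.

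The maps between these lines are bijective. To see this we may replace $X'$ by $\mathrm{Ind}_\emptyset\chi_{w'}$. The character $\chi_w$ occurs only once in the spectral sequence computing $H^\bullet\mathrm{Ord}_\emptyset$ from $H^\bullet\mathrm{Ord}_I$, so the edge map is non-zero on it. This treats the inclusions $\emptyset\subset I$, which suffices.

The derived colimits are therefore the relative homology groups $H_j(\mathcal P,\mathcal P_D)$, where $\mathcal P_D=\{I:I\cap D\neq\emptyset\}$. The map $I\mapsto I\cap D$ retracts this pair onto the orthogonal subsets of $D$, relative to the non-empty ones. There are three cases.

- If $D=\emptyset$, then $X'=X(w)$. It occurs in the cohomology of $\Phi(X')$ only in degree zero, and $H^0\Phi(X')\to X'$ is surjective.
- If $D$ has an isolated root $\gamma$, then $I\subset I\cup\{\gamma\}\supset\{\gamma\}$ contracts the non-empty subsets. All the groups vanish.
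- Otherwise the connected components of $D$ have sizes $r_i\geq2$. The groups vanish for $j>\sum\lceil r_i/2\rceil$, while $\ell\geq\sum r_i(r_i+1)/2$. So $X(w)$ occurs only in degrees $\ell-j\geq2$.

We conclude by the exact sequence $H^0\Phi(X')\to X'\to\Psi(X')\to H^1\Phi(X')$. ∎

## 3. Ordinary families

### 3.1. Completed cohomology

Let $\mathbb T$ be the closure in $\mathrm{End}(\widehat H)$ of the $\mathcal O$-algebra of Hecke operators at the good split places. It is noetherian and carries a pseudocharacter $\mathrm{tr}$ of $\mathrm{Gal}(\overline F/F)$. Let $\mathfrak p\subset\mathbb T[1/p]$ be the kernel of $\lambda$, and let $A$ be the completed local ring at $\mathfrak p$. Since $\rho$ is absolutely irreducible, $\mathrm{tr}$ comes from a deformation of $\rho$ to $A$.

For an admissible representation $Y$ with an action of $\mathbb T$, let $Y_{\mathfrak p}$ be the ind-object $\varinjlim Y[\mathfrak p^k]$. The dual of $Y$ is a noetherian module, so the Artin–Rees lemma applies to it. Hence the Koszul complexes of $Y$ on powers of generators of $\mathfrak p$ have no higher cohomology in the limit. It follows that $Y\mapsto Y_{\mathfrak p}$ is exact and commutes with the $\delta$-functors of §2.2.

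On a small open subgroup, $\widehat H$ is a finite sum of copies of the space of continuous functions. So its higher ordinary parts vanish. Moreover $Z_I=\mathrm{Ord}_I\widehat H$ is a direct summand of some $C(K,L)^r$, for any compact open $K\subset G_I$ (see [BD, §4]).

The locally algebraic vectors of $\widehat H$ are the direct sum of the $W_k\otimes\pi_p\otimes(\pi^{\infty,p})^{K^p}$, with multiplicities $m(\pi)$ [Eme1]. Here $W_k$ is the algebraic representation of highest weight $k$ determined by $\pi_\infty$. We use the following facts ([Rog], [Lab], [Car]; see also [EGH, §7.2]).

- The representation $\rho_{\pi,v}$ is de Rham with weights $h_i=i-1-k_{i,v}$.
- Up to semisimplification, its Weil–Deligne representation corresponds to $\pi_v|\det|^{(1-n)/2}$.
- If $\rho_\pi$ is irreducible, then $\pi_v$ is generic and the correspondence includes the monodromy.

Let $W_k^I$ be the representation of $G_I$ of highest weight $k$. Let $r_I$ be the right adjoint of smooth parabolic induction, which is a twist of the Jacquet module.

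**Lemma 3.1.**
1. *Let $k$ be $G$-dominant, and let $W_k^I\otimes U\subset Z_I$ be $\mathbb T$-stable with $U$ smooth of finite length. Then $U$ embeds $\mathbb T$-equivariantly in a sum of $r_I(\pi_p)$, with $\pi$ automorphic of weight $k$.*
2. *Fix an irreducible smooth representation $\varsigma$ of $G_I(\mathbf Z_p)$. The images of the maps $\varsigma\otimes W_k^I\to Z_I$, for $k$ $G$-dominant, span a dense subspace.*

*Proof.* Adjunction gives a map $W_k\otimes\mathrm{Ind}_I^{\rm sm}U\to\widehat H$, whose image is locally algebraic. It is injective on the canonical lift of $W_k^I\otimes U$, and this gives (1).

For (2) we may replace $Z_I$ by $C(G_I(\mathbf Z_p),L)$, in which algebraic functions are dense. Any $G_I$-dominant weight becomes $G$-dominant after twisting by suitable algebraic characters of $G_I$ that are uniformly close to $1$. So the closure of the span is the closed ideal generated by the matrix coefficients of $\varsigma$. These have no common zero. ∎

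### 3.2. Flags in families

The subrepresentations of $\rho_v$ are the lower sets of a partial order $\prec$ on its letters. The stable words are the linear extensions of $\prec$. They are connected by transpositions of consecutive incomparable letters.

The Frobenius slope of a letter equals its Hodge–Tate weight. By weak admissibility, the word $w_\circ$ listing the letters by increasing weight is stable.

A *flag* of type $I$ is a $W_I$-orbit $f$ of words. It is *stable* if it contains a stable word. Let $(R,\mathfrak m)$ be the framed deformation ring of $\rho_p$ on artinian local $L$-algebras. A choice of basis gives a map $R\to A$.

Choose $g_v\in L[\mathcal G]$ on which the letters at $v$ take distinct values, and an eigenbasis $(e_a)$ for $g_v$ in the universal deformation. Let $R_f$ be the largest quotient of $R$ over which the coordinate filtration defined by $f$ is Galois-stable. The next lemma uses the cup product argument of Greenberg and Stevens [GS].

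**Lemma 3.2.** *If $(a,b)$ is linked, then $a\prec b$. Suppose moreover that $(a,b)$ is consecutive in a stable word $w$. Let $\tilde a,\tilde b$ be the corresponding characters over $R_w$, and put $\eta=\tilde a\tilde b^{-1}\varepsilon^{-1}$ and $t=\eta(1+2p)-1$. Then $\eta\equiv1$ modulo $t$.*

*Proof.* The representation $\pi_v$ is generic with multiplicity-free supercuspidal support. So the monodromy maps the line of $b$ onto that of $a$, and $a\prec b$.

The subquotient of $\rho_v$ with letters $a,b$ is then a twist of a non-crystalline class $c\in H^1(\mathcal G,L(1))$. Thus $\mathrm{val}\cup c\neq0$. Over $R_w/(t)$ the character $\eta$ is unramified. Let $\mathfrak a$ be the ideal generated there by $\eta(p)-1$. Modulo $\mathfrak{ma}$ we have $\eta=1+(\eta(p)-1)\mathrm{val}$. Since $c$ lifts to $H^1(\mathcal G,\eta\varepsilon)$, the obstruction $(\eta(p)-1)\,\mathrm{val}\cup c$ vanishes. So $\mathfrak a=\mathfrak{ma}$, and $\mathfrak a=0$. ∎

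Let $I$ be orthogonal and let $B$ be a commutative $\mathbb T[1/p]$-algebra. Suppose that at each $v$ we have $B$-valued pseudocharacters $D_1,\dots,D_r$ of $\mathcal G$, whose dimensions are the sizes of the $I$-blocks. Let $\mathfrak c_j\subset B[\mathcal G]$ be the two-sided ideal generated by the Cayley–Hamilton relations of $D_j$ for the elements of $L[\mathcal G]$. Consider the identities
$$\mathrm{tr}|_{\mathcal G}=\sum_jD_j,\qquad\mathrm{tr}(h\,\mathfrak c_1\cdots\mathfrak c_r)=0\quad\text{for all }h\in\mathrm{Gal}(\overline F/F).\tag{3.1}$$
They hold at any point where the local representation has a filtration whose successive quotients have traces $D_1,\dots,D_r$.

**Lemma 3.3.** *Suppose that (3.1) holds and that $\mathfrak pB$ is nilpotent. Then $B=\prod B_f$, over the stable flags $f$ of type $I$. The map $R\to B_f$ factors through $R_f$, and the $D_j$ are the traces of the graded pieces.*

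*Proof.* The characteristic polynomial of $g_v$ is split and separable over $A$, and it is the product of its characteristic polynomials for the $D_j$. After decomposing $B$, this factorization is given by a partition of the letters.

By irreducibility of $\rho$, the ideal $\mathfrak c_1\cdots\mathfrak c_r$ kills $B^n$. The submodules $\mathfrak c_{j+1}\cdots\mathfrak c_rB^n$ form a stable filtration whose $j$-th graded piece $\rho_j$ is killed by $\mathfrak c_j$. The action of $g_v$ shows that this is the coordinate filtration of the partition.

In rank one it is clear that $\rho_j=D_j$. In rank two, $(\mathrm{tr}\,\rho_j(g)-D_j(g))\rho_j(g)$ is scalar. So the two traces agree whenever $\rho_j(g)$ is residually non-scalar, and such elements $g$ span $L[\mathcal G]$. ∎

### 3.3. A vanishing theorem

Let $Q\neq\emptyset$, and let $K\subset H_Q$ be the stabilizer of a face of the standard alcove. The space $Z_Q^K$ has commuting actions of $\mathbb T$, of $T_0=T(\mathbf Z_p)$, and of the centre $\mathcal Z$ of the Iwahori–Hecke algebra of $G_Q$. To define the last action, use the subgroup of $G_Q$ whose block determinants are powers of $p$. It contains $H_Q$ as an open subgroup and has the same Iwahori–Hecke algebra as $G_Q$. A character of $G_Q$ defines eigenvalues for $T_0$ and $\mathcal Z$.

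**Theorem 3.4.** *Let $\chi$ be a unitary character of $G_Q$. If $K$ is not the Iwahori subgroup, then the eigensystem $(\lambda,\chi)$ occurs in no subquotient of $Z_Q^K$.*

*Proof.* The dual of $Z_Q^K$ is finite projective over $\Lambda=\mathcal O[[T_0/(T_0\cap H_Q)]][1/p]$. Suppose that $(\lambda,\chi)$ is a point $y_0$ of the $\Lambda$-algebra generated on it by $\mathbb T$ and $\mathcal Z$. Let $B$ be the domain defining an irreducible component through $y_0$. It is finite and torsion-free over a component of $\Lambda$.

The Satake polynomial of a block of size $m$ is $\sum_i(-1)^ip^{i(i-1)/2}z_iX^{m-i}$, where the $z_i$ lie in the integral Iwahori–Hecke algebra. The image in $B$ of the integral operators is a complete local domain. The $z_i$ are units at $y_0$, as $\chi$ is unitary, so they are units in this domain. By Hensel's lemma the polynomial factors as $\prod(X-p^{i-1}u_i)$ with units $u_i$.

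We thus obtain a character $\chi_B:T\to B^\times$ lifting $\chi$. Each specialization $\chi_y$ is unitary, and the eigenvalues at $y$ are those of the principal series of $\chi_y$.

The points $y$ of $G$-dominant algebraic weight $k$ with $\rho_y$ irreducible are Zariski dense. Write $\chi_y=\delta_k\theta_y$ at such a point, with $\delta_k$ algebraic and $\theta_y$ smooth. By Lemma 3.1(1), $y$ comes from an automorphic $\pi$ such that $r_Q(\pi_p)$ has a $K$-fixed vector with the Satake parameter of $\theta_y$. As $\chi_y$ is unitary, the Frobenius slopes of $\rho_{y,v}$ equal its Hodge–Tate weights. So $\rho_{y,v}$ has a flag with graded pieces $\chi_{y,v,i}\,\varepsilon^{1-i}$.

By density, (3.1) holds over $B$ for these characters. Apply Lemma 3.3 to the infinitesimal neighbourhoods of $y_0$. We find that $\chi=\chi_w$ with $w$ stable, and that $\chi_B$ comes from $R_w$.

For $\alpha\in Q$, the character $\chi_B\circ\alpha^\vee$ is trivial on $\mathbf Z_p^\times$, hence trivial by Lemma 3.2. So each $\theta_y$ extends to $G_Q$, and the generic representation $\pi_p$ is a constituent of the smooth induction of $\theta_y\otimes\mathrm{St}$. Since $\theta_y$ is regular, the only constituent of $r_Q(\pi_p)$ that can have this Satake parameter is $\theta_y\otimes\mathrm{St}$. It has no $K$-fixed vector, which is a contradiction. ∎

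**Corollary 3.5.** *No unitary character of $G_Q$ occurs in $H^i(H_Q,Z_Q)_{\mathfrak p}$ for $i<|Q|$. In particular, $\widehat H_{\mathfrak p}$ and the $(Z_I)_{\mathfrak p}$ have no non-zero degenerate subobjects.*

*Proof.* The representation $Z_Q$ is acyclic for parahoric subgroups of $H_Q$. So $H^i(H_Q,Z_Q)$ is a subquotient of the sum of the $Z_Q^K$ over the faces of dimension $i$, and $\mathcal Z$ acts on it through the action of $G_Q/H_Q$. The alcove has dimension $|Q|$, which gives the first assertion.

A degenerate irreducible representation is a quotient of the induction of a character of some $G_Q$ with $Q\neq\emptyset$. So the second assertion follows from the case $i=0$. ∎

## 4. On companion points

Throughout this section $I$ is orthogonal, and $\sigma_I=(Z_I)_{\mathfrak p}$.

### 4.1. Recollections on $\mathrm{GL}_2(\mathbf Q_p)$

We use the following results of Paškūnas [Pas] and Paškūnas–Tung [PT, Theorems 1.2–1.4 and §6], which hold for all $p$. For products of copies of $\mathrm{GL}_2(\mathbf Q_p)$, see [Pan, §3.4].

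**(P1)** Each block $j$ of $G_I$ gives a pseudocharacter $D_j$ of $\mathcal G$, which acts functorially on admissible unitary representations. We normalize it so that it acts on $X^I(w,Q)$ by the sum of the letters in that block. If the $D_j$ act through a finite-dimensional algebra, the representation has finite length. If their eigenvalues are the sums of letters prescribed by a flag $f$, its constituents are of the form $X^I(w,Q)$ with $w\in f$.

**(P2)** Colmez's functor $\mathbf V$, normalized to be covariant, is exact on the part of $\mathcal C_I$ with words in $f$. It identifies the quotient by the degenerate objects with the category of finite length modules over the completed tensor product of the universal Cayley–Hamilton algebras of the blocks. It is compatible with the $D_j$, and it sends $X^I(w,\emptyset)$ to the tensor product of the first letters of the blocks.

These references fix a central character, and one reduces to that case by twisting. After decomposing the representation, the centre acts by a fixed character times the universal character of the Iwasawa algebra of a torsion-free pro-$p$ group. Over a finite free extension the latter has a square root. The pseudocharacter obtained by twisting and twisting back is independent of the square root, so it descends.

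The element $g_v$ defines two idempotents in the Cayley–Hamilton algebra of $a+b$. So any module over this algebra splits as $N=N_a\oplus N_b$. If $(b,a)$ is not linked, then $\dim H^1(\mathcal G,ba^{-1})=1$, and the corner carrying $N_a$ to $N_b$ is a cyclic module [BeCh, §1.5].

In that case fix $g_{ab}\in L[\mathcal G]$ whose component $\xi_{ab}$ generates this corner. Let $x_{ab}\in R$ be the coefficient of $e_b$ in $g_{ab}e_a$. It vanishes in $R_f$ if the block of $a$ precedes that of $b$. If $\{a,b\}$ is a block of $f$, and $f'$ refines $f$ by putting $a$ first, then $R_{f'}=R_f/(x_{ab})$.

### 4.2. Multiplicity modules

The density argument in the next proof follows [Eme3], [BD], [Pan] and [PT].

**Proposition 4.1.** *We have $\sigma_I=\bigoplus\sigma_f$, over the stable flags of type $I$. Each $\sigma_f[\mathfrak p^k]$ lies in $\mathcal C_I$ and has its words in $f$. The ring $R$ acts on $\sigma_f$ through $R_f$, and the $D_j$ act by the traces of the graded pieces.*

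*Proof.* By Lemma 3.3 and (P1), it suffices to prove (3.1) in $\mathrm{End}(Z_I)$. We check it on the dense subspace of Lemma 3.1(2). On each block of size two we take $\varsigma$ to be a principal series type with distinct inertial characters.

Let $W_k^I\otimes U$ be the representation generated by these vectors in weight $k$. The constituents of $U$ are tensor products of characters and irreducible principal series, and each also occurs as a subrepresentation. Unitarity shows that the slopes of a block in positions $i,i+1$ lie in $[h_i,h_{i+1}]$ and have sum $h_i+h_{i+1}$. A block of size one in position $i$ has slope $h_i$.

The supercuspidal supports are therefore multiplicity free. By Lemma 3.1(1), $U$ is a direct sum of irreducible representations on which $\mathbb T$ acts by automorphic eigensystems. For such an eigensystem, the slope filtration is weakly admissible at the end of each block. So $\rho_{\pi,v}$ has a filtration with crystabelline graded pieces, whose semisimplifications are determined by the blocks.

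By [BB] and [BE], the universal unitary completion of each factor of size two is admissible and absolutely irreducible, and $D_j$ acts on it by the trace of that crystabelline representation. Hence (3.1) holds on $W_k^I\otimes U$. ∎

Put $M_{w,I}=\mathbf m_w(\mathrm{Ind}_I\sigma_I)$. This is a finite $A$-module, and it vanishes unless $f=wW_I$ is stable. It is dual to the $w$-component of $\mathbf V(\sigma_f)$, since both are given by exact functors detecting only $X^I(w,\emptyset)$. For $I'\subset I$, adjunction gives a map $M_{w,I}\to M_{w,I'}$.

**Proposition 4.2.** *Let $\gamma\in I$ and $I'=I\setminus\{\gamma\}$. Suppose that $f'=wW_{I'}$ is stable. Let $(a,b)$ be the $\gamma$-pair of $w$, and put $f=wW_I$.*

1. *The sequence $0\to M_{w,I}\xrightarrow{x_{ab}}M_{w,I}\to M_{w,I'}\to0$ is exact.*
2. *We have $\mathbf V(\sigma_f)\simeq\rho_{f,\gamma}\otimes_{R_f}U_f$, where $\rho_{f,\gamma}$ is the graded piece with letters $a,b$ and $U_f=\mathbf V(\sigma_f)_a$. In particular $M_{ws_\gamma,I}\simeq M_{w,I}$.*
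3. *The group $H_\gamma$ acts trivially on no non-zero quotient of $\sigma_f$.*

*Proof.* Let $D$ be the pseudocharacter of the block of $\gamma$. Let $\mathfrak z$ be the ideal generated by the determinants $\det_D(gh-hg)$, for $g,h\in L[\mathcal G]$. Its zero set is the reducible locus.

We claim that $\mathfrak zZ_I=Z_I$. Otherwise, Lemma 3.1(2) shows that $Z_I/\mathfrak zZ_I$ has locally algebraic vectors of cuspidal type on this block. Taking an eigenvector for $D$, we get such a vector in an admissible representation of $\mathrm{GL}_2(\mathbf Q_p)$ on which $D$ is scalar and reducible. By [PT] this representation has finite length, and its constituents occur in principal series. No such constituent has a vector of cuspidal type, which proves the claim. Hence $\mathfrak z\sigma_f=\sigma_f$, and (3) follows.

Put $N=\mathbf V(\sigma_f)$, $\xi=\xi_{ab}$ and $x=x_{ab}$. These are defined because $(b,a)$ is not linked, by Lemma 3.2. For $\eta$ in the opposite corner, let $y_\eta$ be its matrix coefficient in $\rho_{f,\gamma}$. By Proposition 4.1, both $\eta\xi$ on $N_a$ and $\xi\eta$ on $N_b$ act by $xy_\eta$. The ideal generated by the $xy_\eta$ contains the image of $\mathfrak z$. So $x:N\to N$ and $\xi:N_a\to N_b$ are surjective.

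Consider the objects $Y$ whose non-degenerate constituents have words in $f'$. By Lemma 2.2, the functor $\mathbf V\,\mathrm{Ind}^I_{I'}(\mathrm{Ord}_{I'}Y)_{f'}$ is exact on them. Its map to $\mathbf VY$ is bijective for irreducible $Y$, hence for all of them. Apply this to the largest such subobject of $\sigma_f$. We find that $\mathbf V\,\mathrm{Ind}_{I'}^I\sigma_{f'}$ is identified with $\ker(\xi|_{N_a})$.

In particular $x$ kills this kernel. So there is a unique $u:N_b\to N_a$ with $u\xi=x$, and $u$ is surjective. Since $\xi$ is surjective, we also get
$$\xi u=x,\qquad\eta=y_\eta u.$$
It remains to show that $u$ is injective. The displayed formulas then give (2), and they give $\ker\xi=N_a[x]$, which is (1).

Suppose that $a\prec b$. The kernel of $u$ is a submodule of $N$ contained in $N_b$. If it were non-zero, Corollary 3.5 would give a subobject $X^I(w',\emptyset)\subset\sigma_f$ with $b$ before $a$ in $w'$. Then $\chi_{w'}$ would occur in $\sigma_\emptyset$, although $w'$ is not stable.

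Suppose that $a$ and $b$ are incomparable. Exchanging their roles gives $u':N_a\to N_b$ with $\xi=xu'$. Then $u'ux=x$ on $N_b$, so $u'u=1$. ∎

**Corollary 4.3.** *If $wW_I$ is stable, then $M_{w,I}/\mathfrak p$ has dimension $d$.*

*Proof.* By Proposition 4.2 and the connectedness of the set of stable words, the dimension is independent of $(w,I)$. For $(w_\circ,\emptyset)$, write $\chi_{w_\circ}=\delta_k\theta$. The generic representation $\pi_p$ is a quotient of the smooth induction of $\theta$, and $\theta$ occurs once in $r_\emptyset(\pi_p)$. So each copy of $W_k\otimes\pi_p$ in $\widehat H^\lambda$ contributes one line to $\sigma_{w_\circ}[\mathfrak p]$. By Lemma 3.1(1) these lines span. ∎

### 4.3. Monodromy

Form the graph whose vertices are the stable words and whose edges are the pairs $f=\{w,ws_\gamma\}$ of stable words. Along an edge, Proposition 4.2 gives an isomorphism
$$\sigma_w[\mathfrak p]\simeq U_f[\mathfrak p]\simeq\sigma_{ws_\gamma}[\mathfrak p].$$
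We call it *transport*. It depends on functorial identifications $\mathbf V\,\mathrm{Ind}_\emptyset^\gamma\tau\simeq\tau$, which we fix once and for all, together with those of (2c).

**Proposition 4.4.** *Transport along a closed path is a scalar which depends only on the path and on the local choices above.*

*Proof.* Every edge ends a shortest path starting from $w_\circ$. So it suffices to compare shortest paths with the same ends.

Let $w_0,\dots,w_\ell$ be such a path. Its $j$-th step changes a pair $(a_j,b_j)$ to $(b_j,a_j)$, and no pair is changed twice. Put $y_j=x_{b_ja_j}$. The set of the $y_j$ depends only on the ends of the path. The elements $y_1,\dots,y_j$ kill $\sigma_{w_j}$.

Let $\mathrm K(Y)$ be the cohomological Koszul complex of the $y_j$ on $Y$, with exterior generators $\epsilon_j$. Let $S^k(Y)$ be the $\chi_{w_\ell}$-part of the hypercohomology $H^k\mathrm{Ord}_\emptyset\mathrm K(Y)$. Then $S^\ell(\widehat H_{\mathfrak p})=\sigma_{w_\ell}$. By (2c), adjunction gives $R$-linear maps
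$$\phi_j:H^j\mathrm K(\sigma_{w_j})=S^\ell(\mathrm{Ind}_\emptyset\sigma_{w_j})\longrightarrow\sigma_{w_\ell}.$$
The map $\phi_\ell$ is the identity, and $\phi_0$ is independent of the path up to sign.

Let $f$ be the $j$-th edge, of type $\{\gamma\}$. Put $U=U_f$, $x=x_{a_jb_j}$ and $y=y_j$, so that $\sigma_{w_{j-1}}=U[x]$ and $\sigma_{w_j}=U[y]$. The submodule of $\mathbf V(\sigma_f)$ with components $U[x]$ and $U[xy]$ defines a subobject $E\subset\sigma_f$. There is an exact sequence
$$0\to\mathrm{Ind}_\emptyset\sigma_{w_{j-1}}\oplus\mathrm{Ind}_\emptyset\sigma_{w_j}\to\mathrm{Ind}_\gamma E\to\mathrm{Ind}_\emptyset\tau\to0.$$
Here $\tau=U[xy]/U[y]$ has word $w_j$, and multiplication by $y$ identifies it with $\sigma_{w_{j-1}}$ as an $R$-module.

The connecting map from $S^{\ell-1}(\mathrm{Ind}_\emptyset\tau)=H^{j-1}\mathrm K(\sigma_{w_{j-1}})$ has two components. Up to sign, the second is the Koszul boundary map $\partial_j$ of
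$$0\to U[y]\to U[xy]\to U[x]\to0.$$
The first is induced by the connecting map of $H^\bullet\mathrm{Ord}_\emptyset$ for the quotient of $\mathrm{Ind}_\gamma E$ by $\mathrm{Ind}_\emptyset\sigma_{w_j}$. In the module of this quotient, $\xi_{a_jb_j}$ is zero and $\xi_{b_ja_j}$ is the identity of $U[x]$. So the quotient is obtained from the $T$-representation $\sigma_{w_{j-1}}$ by a purely local functor.

The first component is thus a natural endomorphism of the forgetful functor on deformations of $\chi_{w_{j-1}}$. It is multiplication by an element of the deformation ring of that character, and hence by an element $c_j\in R$ independent of the global data.

The map $\mathrm{Ind}_\gamma E\to\widehat H_{\mathfrak p}$ now gives $c_j\phi_{j-1}=\pm\phi_j\partial_j$. Therefore
$$c_1\cdots c_\ell\,\phi_0=\pm\,\partial_\ell\cdots\partial_1.$$
The coefficient of $\epsilon_1\wedge\dots\wedge\epsilon_j$ is well defined on $H^j\mathrm K(\sigma_{w_j})$. Since $y_1,\dots,y_{j-1}$ kill $U$, this coefficient in $\partial_j\omega$ equals, in $U$ and up to sign, the coefficient of $\epsilon_1\wedge\dots\wedge\epsilon_{j-1}$ in $\omega$.

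So on $\sigma_{w_0}[\mathfrak p]$ the right-hand side is transport, up to sign. Transport is therefore $\phi_0$ times a local scalar. This scalar is non-zero because $d>0$, and the proposition follows. ∎

## 5. Application to the conjecture of Breuil and Herzig

Put $\mathcal Y=\widehat H^{\lambda,\rm ord}$. Let $V\subset\widehat H$ be as in Theorem C. Then $V_{\mathfrak p}$ is the sum of the images of the $\mathrm{Ind}_I\sigma_I$. Let $V_1\subset V_{\mathfrak p}$ be the sum of those with $|I|\leq1$. When $w$ is fixed and its $\gamma$-pair is $(a,b)$, we write $x_\gamma=x_{ab}$.

### 5.1. Multiplicities

The kernel of $\mathrm{Ind}_I\sigma_f\to\widehat H_{\mathfrak p}$ is killed by $\mathrm{Ord}_I$, so it is degenerate by (2a). Hence $\mathbf m_w(V_{\mathfrak p})\to M_{w,I}$ is surjective. The same holds for $V_1$ if $|I|\leq1$.

For $w$ stable and $S\subset\Delta$, let $C_{w,S}$ be the amalgamated sum of the $\mathrm{Ind}_\gamma\sigma_{wW_\gamma}$, $\gamma\in S$, over $\mathrm{Ind}_\emptyset\sigma_w$. Then $\mathbb M_{w,S}=\mathbf m_w(C_{w,S})$ is the fibre product of the $M_{w,\gamma}$ over $M_{w,\emptyset}$. As $x_\gamma$ kills $M_{w,\gamma'}$ for $\gamma'\neq\gamma$, we have
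$$\ker(\mathbb M_{w,S}\to M_{w,\emptyset})=\sum_{\gamma\in S}x_\gamma\mathbb M_{w,S}.\tag{5.1}$$
By Nakayama's lemma $\mathbf m_w(V_1)\to\mathbb M_{w,S}$ is surjective, and it is bijective for $S=\Delta$. In particular, $C_{w,S}\to V_1$ has degenerate kernel, and $[V_1[\mathfrak p]:X(w)]=d$.

**Proposition 5.1.** *The representation $\mathcal Y$ lies in $\mathcal C$, and its socle is $\bigoplus_{w\text{ stable}}X(w)^{\oplus d}$. We have $[\mathcal Y:X(w)]=d$ if $wW_I$ is stable for some orthogonal $I$, and $[\mathcal Y:X(w)]=0$ otherwise.*

*Proof.* We first compute $[V[\mathfrak p]:X(w)]=\dim\mathbb M/\mathfrak p\mathbb M$, where $\mathbb M=\mathbf m_w(V_{\mathfrak p})\subset\prod_IM_{w,I}$. It is zero if no $wW_I$ is stable. Otherwise the pairs of $w$ violating $\prec$ are its $I_0$-pairs, for an orthogonal set $I_0$, and $wW_I$ is stable exactly when $I\supset I_0$.

We claim that the kernel of $\mathbb M\to M_{w,I_0}$ lies in $\mathfrak p\mathbb M$. Suppose that $m\in\mathbb M$ vanishes at all $I$ with $|I\setminus I_0|<k$, where $k\geq1$. Let $|I\setminus I_0|=k$, and put $x_I=\prod_{\gamma\in I\setminus I_0}x_\gamma$. By Proposition 4.2(1), the component $m_I$ lies in $x_IM_{w,I}$. The element $x_I$ kills $M_{w,I'}$ unless $I'\supset I$. Subtracting elements of the $x_I\mathbb M$ from $m$, we can thus replace $k$ by $k+1$. This proves the claim, and Corollary 4.3 gives dimension $d$.

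By Theorem C, these are also the non-degenerate multiplicities of any $Y\in\mathcal C$ with $V[\mathfrak p]\subset Y\subset\widehat H^\lambda$. By Corollary 3.5 and Lemma 2.3(2), induction on $|Q|$ bounds all multiplicities of $Y$. So there is a largest such $Y$.

Suppose that $Y\neq\mathcal Y$. Then $\mathcal Y/Y$ has a subrepresentation $X(\chi,Q)$ with $\chi$ not of the form $\chi_w$. Put $\mathcal F_Q=\mathrm{Ord}_Q(-)^{H_Q}$. The character $\chi$ occurs in $\mathcal F_Q(\mathcal Y/Y)$, hence in $\mathcal F_Q\mathcal Y$ or in $R^1\mathcal F_QY$. The first case is excluded by Corollary 3.5 and Proposition 4.1, and the second by Lemmas 2.2 and 2.3(1). So $Y=\mathcal Y$.

Finally, Corollary 3.5 shows that the socle has no degenerate constituent and that $\mathrm{Hom}(X(w),\mathcal Y)=\mathrm{Hom}(\mathrm{Ind}_\emptyset\chi_w,\mathcal Y)$. This space is $\sigma_w[\mathfrak p]$ if $w$ is stable, and zero otherwise. ∎

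Let $\mathcal E$ be the set of $X(w,Q)$ with $w$ stable and $|Q|\leq1$. The next result plays the role of the extension argument, due to Paškūnas, in [BH1, §4].

**Proposition 5.2.** *The representation $\mathcal Y$ is $\mathcal E$-closed.*

*Proof.* Let $X=X(w,Q)\notin\mathcal E$. The character $\chi_w$ occurs neither in $\mathcal F_Q\widehat H_{\mathfrak p}$ nor in $R^1\mathcal F_Q\widehat H_{\mathfrak p}$. For $|Q|\geq2$ this is Corollary 3.5. For $|Q|\leq1$ the flag $wW_Q$ is not stable, by Lemma 3.2, and we apply Proposition 4.1 and Lemma 2.3(1). In particular $\mathrm{Hom}(X,\widehat H_{\mathfrak p})=0$.

Given an extension of $X$ by $\widehat H_{\mathfrak p}$, it follows by adjunction that $\mathrm{Ind}_Q\chi_w\to X$ lifts to it. The kernel of $\mathrm{Ind}_Q\chi_w\to X$ is degenerate, so the lift kills it, and the extension splits.

Now let $Y'$ be an extension of $X$ by $\mathcal Y$. The inclusion of $\mathcal Y$ extends to a map $Y'\to\widehat H_{\mathfrak p}$. This map is killed by $\mathfrak p$, because $\mathrm{Hom}(X,\widehat H_{\mathfrak p})=0$. So it lands in $\mathcal Y$ and splits $Y'$. ∎

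Fix a stable word $w$ and $\alpha\in\Delta(w)$. The cosocle of $\mathrm{Ind}_\emptyset\chi_w$ is $X(w)$. So there is a natural transformation $\nu:\mathbf m_{w,\alpha}\to\mathbf m_w$ which is bijective on $\mathrm{Ind}_\emptyset\chi_w$. By dévissage, it is bijective on $\mathrm{Ind}_I\tau$ for all $\tau\in\mathcal C_I$ when $\alpha\notin I$.

Let $S=\{\beta:\beta\sim\alpha\}$. Lift the element $t$ of Lemma 3.2 to $R$, and put $\mathfrak j=(t,\,x_\beta:\beta\in S)\subset R$.

**Proposition 5.3.** *The map $\nu$ induces an isomorphism*
$$\mathbf m_{w,\alpha}(V_1)/\mathfrak p\xrightarrow{\ \sim\ }\mathfrak j\mathbb M_{w,S}/\mathfrak p\mathfrak j\mathbb M_{w,S}.$$
*The representation $X(w,\{\alpha\})$ has multiplicity $(1+n_\alpha)d$ in both $V_1[\mathfrak p]$ and $\mathcal Y$.*

*Proof.* Write $X_\alpha=X(w,\{\alpha\})$ and $\mathbb M=\mathbb M_{w,S}$.

*The lower bound.* The map $\nu$ identifies $\mathbf m_{w,\alpha}(C_{w,S})$ with $\mathbb M$. Let $\mathcal K$ be the kernel of $C_{w,S}\to V_1$, which is degenerate. The cokernel of $\mathrm{Ind}_\emptyset\sigma_w\to C_{w,S}$ is $\bigoplus_\beta\mathrm{Ind}_\beta\tau_\beta$, where $\tau_\beta$ is the cokernel of $\mathrm{Ind}^\beta_\emptyset\sigma_w\to\sigma_{wW_\beta}$.

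By Lemma 2.2, $\chi_w$ does not occur in $\mathrm{Ord}_\emptyset\tau_\beta$. So by (2b), the inequality (2.1) applies to subobjects of $\mathrm{Ind}_\beta\tau_\beta$. It shows that the image of $\mathcal K$ there contains no $X_\alpha$. All copies of $X_\alpha$ in $\mathcal K$ thus come from $\mathcal K_0=\ker(\mathrm{Ind}_\emptyset\sigma_w\to V_1)$.

By Lemma 3.2, $(\mathrm{Ind}^\alpha_\emptyset\sigma_w)^{H_\alpha}=\sigma_w[t]$. The object $\mathrm{Ind}_\alpha\sigma_w[t]$ is degenerate, so it lies in $\mathcal K_0$. Conversely, the constituents of $\mathrm{Ord}_\alpha\mathcal K_0$ are characters, so $\mathrm{Ord}_\alpha\mathcal K_0\subset\sigma_w[t]$. By (2a) we get $\mathbf m_{w,\alpha}(\mathcal K_0)=M_{w,\emptyset}/t$.

The image of $\mathbf m_{w,\alpha}(V_1)$ in $\mathbb M$ is therefore the kernel of $\mathbb M\to M_{w,\emptyset}/t$. By (5.1) this is $\mathfrak j\mathbb M$.

The element $t$ is injective on $M_{w,\emptyset}$, because $\alpha^\vee(1+2p)-1$ is surjective on $Z_\emptyset$. Suppose that $tm_0+\sum x_\beta m_\beta=0$ in $\mathbb M$. Then $m_0$ vanishes in $M_{w,\emptyset}$, so $m_0=\sum x_\beta m'_\beta$. By Proposition 4.2(1), $m_\beta=-tm'_\beta$ in $M_{w,\beta}$. So $m_0$ and all the $m_\beta$ lie in $\mathfrak p\mathbb M$. Hence $\mathfrak j\mathbb M/\mathfrak{pj}\mathbb M$ has dimension $(1+n_\alpha)d$, and
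$$[\mathcal Y:X_\alpha]\geq[V_1[\mathfrak p]:X_\alpha]\geq(1+n_\alpha)d.$$

*The upper bound.* Let $\mathrm{Sp}=X^{\{\alpha\}}(w,\emptyset)$, a twist of the completed Steinberg representation. Let $E$ be the non-split extension of $\chi_w$ by $\mathrm{Sp}$ attached to the valuation. It contains a twist of a smooth unramified principal series, so it has an $\mathrm{SL}_2(\mathbf Z_p)$-fixed vector lifting $\chi_w$. By Theorem 3.4, no non-zero map $\mathrm{Sp}\to\mathrm{Ord}_\alpha\mathcal Y$ extends to $E$.

Let $Y'$ be the pushout of $(\mathrm{Ind}_\alpha E)^{\oplus d}$ along $(\mathrm{Ind}_\alpha\mathrm{Sp})^{\oplus d}\to X(w)^{\oplus d}\subset\mathcal Y$. Let $Y''$ be its largest degenerate subobject, which embeds in $Y'/\mathcal Y=(\mathrm{Ind}_\alpha\chi_w)^{\oplus d}$.

If $Y''$ contained $X_\alpha$, then by (2a) a copy of $\chi_w$ would lift to $\mathrm{Ord}_\alpha Y'$. But $\mathrm{Ord}_\alpha Y'$ is the pushout of $E^{\oplus d}$ along $\mathrm{Sp}^{\oplus d}\subset\mathrm{Ord}_\alpha\mathcal Y$, so the previous paragraph rules this out. Applying (2.1) to $Y'/Y''$ and using Proposition 5.1 gives
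$$[\mathcal Y:X_\alpha]+d\leq2d+n_\alpha d.$$
All the inequalities are therefore equalities. ∎

### 5.2. The local representation

We now repeat the construction of $V_1$ over the local deformation rings.

Let $f$ be a stable flag of type $I$ with $|I|\leq1$. Let $\rho_f$ be the tensor product of the graded pieces over $R_f$. For a discrete $R_f$-module $U$, (P2) gives a unique ind-object $\tau_f(U)$ with no non-zero degenerate subobject or quotient and with $\mathbf V\tau_f(U)=\rho_f\otimes U$. It is functorial in $U$.

By Corollary 3.5 and Propositions 4.1 and 4.2, we have $\sigma_f=\tau_f(U_f)$, where $U_w=\sigma_w$ if $I=\emptyset$. Let $M_f$ be the dual of $U_f$. For each stable $w\in f$ we have a surjection $M_f\to M_w$, which is bijective modulo $\mathfrak p$.

By Proposition 4.4 there are constants $c_{w,f}\in L^\times$, depending only on local data, with the following property. After dividing these surjections by $c_{w,f}$, they identify all the $M_f/\mathfrak p$ with a single space $\overline M$ of dimension $d$. We use the rescaled maps from now on.

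Put $\tau_f=\tau_f(R_f^\vee)$, where $R_f^\vee$ is the continuous dual of $R_f$. For $f$ of type $\{\gamma\}$ and $w\in f$ stable, the inclusion $R_w^\vee\subset R_f^\vee$ multiplied by $c_{w,f}$ defines a map $\mathrm{Ind}_\emptyset\tau_w\to\mathrm{Ind}_\gamma\tau_f$. Let $\mathcal V$ be the colimit of this diagram modulo its largest degenerate subobject.

For $X\in\mathcal E$ we define a subspace $\mathbf k_X\subset\mathbf m_X(\mathcal V)$.

- If $X=X(w)$, it is the kernel of the map to the line $\mathbf m_w(\mathrm{Ind}_\emptyset\tau_w)/\mathfrak m$.
- If $X=X(w,\{\alpha\})$, let $\mathbb R$ be the analogue of $\mathbb M_{w,S}$ formed with the $\tau_f$. It satisfies (5.1), so it is a cyclic $R$-module. The degenerate object $\mathrm{Ind}_\alpha\tau_w[t]$ maps to zero in $\mathcal V$, so $\nu$ maps $\mathbf m_X(\mathcal V)$ into $\mathfrak j\mathbb R$. We let $\mathbf k_X$ be the kernel of the map to $\mathfrak j\mathbb R/\mathfrak{mj}\mathbb R$.

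Put $\mathbf k=\bigoplus\mathbf k_X$, and let $e$ be the idempotent of $\mathcal E$. Neither $\mathcal V$ nor $\mathbf k$ involves global data.

**Proposition 5.4.** *The subspace $\mathbf k$ is an $e\mathcal Ae$-submodule of $e\mathbf m(\mathcal V)$, and*
$$e\mathbf m(\mathcal Y)\simeq\big(e\mathbf m(\mathcal V)/\mathbf k\big)\otimes_L\overline M.$$

*Proof.* By §5.1, each $X\in\mathcal E$ has the same multiplicity in $V_1[\mathfrak p]$ and in $\mathcal Y$. So $e\mathbf m(\mathcal Y)=e\mathbf m(V_1)/\mathfrak p$.

An element of $M_f$ defines a map $U_f\to R_f^\vee$, hence a map $\sigma_f\to\tau_f$. This gives pairings
$$\mathbf m_X(\mathrm{Ind}\,\tau_f)\times M_f\longrightarrow\mathbf m_X(\mathrm{Ind}\,\sigma_f).$$
They are $A$-linear in $M_f$, and they commute with $\mathcal A$ and with the maps of the two diagrams. If $X$ is non-degenerate with word in $f$, the first factor is free of rank one over $R_f$, and pairing with a generator is bijective.

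Let $X\in\mathcal E$ have word $w$. Let $\mathbb M_w$ be the fibre product over $M_w$ of the $M_f$ with $w\in f$. By (5.1), $\mathbb M_w/\mathfrak p=\overline M$. Working componentwise, we obtain a pairing
$$\mathbf m_X(\mathcal V)\times\mathbb M_w\longrightarrow\prod_{f\ni w}\mathbf m_X(\mathrm{Ind}\,\sigma_f).$$
We claim that its image spans the submodule $\mathbf m_X(V_1)$. For $X=X(w)$ this holds because $\mathbf m_w(V_1)=\mathbb M_{w,\Delta}$.

In general, neither $\mathcal V$ nor $V_1$ has a non-zero degenerate subobject. So for both, $\mathbf m_X$ is topologically spanned by the images of the natural transformations $\phi:\mathbf m_{w'}\to\mathbf m_X$. We compare these images. For $w'=w$ we use the case just treated.

For $w'\neq w$, the transformation $\phi$ vanishes on every component except possibly that of the flag $f=\{w,w'\}$. The modules $\mathbf m_{w'}(\mathcal V)$, $\mathbf m_{w'}(V_1)$ and $\mathbb M_w$ all surject onto their $f$-components. So pairing $\phi\,\mathbf m_{w'}(\mathcal V)$ with $\mathbb M_w$ gives exactly $\phi\,\mathbf m_{w'}(V_1)$. This proves the claim.

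Reducing modulo $\mathfrak p$, we get a surjection
$$q:e\mathbf m(\mathcal V)\otimes_L\overline M\longrightarrow e\mathbf m(\mathcal Y).$$
It commutes with every transformation $\phi:\mathbf m_X\to\mathbf m_{X'}$ for $X,X'\in\mathcal E$. This is clear if $X$ and $X'$ have the same word. If their words $w,w'$ differ, then $\phi$ involves at most one edge $f$. Any element of $\overline M$ lifts to elements of $\mathbb M_w$ and $\mathbb M_{w'}$ with the same $f$-component, and the assertion follows.

It remains to compute $\ker q$. For $X=X(w)$ it is clearly $\mathbf k_X\otimes\overline M$. For $X=X(w,\{\alpha\})$, Proposition 5.3 identifies $q$ with the composite
$$\mathbf m_X(\mathcal V)\otimes\overline M\longrightarrow(\mathfrak j\mathbb R/\mathfrak{mj}\mathbb R)\otimes\overline M\longrightarrow\mathfrak j\mathbb M_{w,S}/\mathfrak{pj}\mathbb M_{w,S}.$$
The second map is surjective. Its source has dimension at most $(1+n_\alpha)d$, which is the dimension of its target, so it is bijective. Hence $\ker q=\mathbf k\otimes\overline M$. Since $\overline M\neq0$, the subspace $\mathbf k$ is a submodule. ∎

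**Definition 5.5.** Let $\Pi(\rho_p)^{\rm ord}$ be the $\mathcal E$-closed object whose $e\mathcal Ae$-module is $e\mathbf m(\mathcal V)/\mathbf k$.

*Proof of Theorems A and B.* Propositions 5.2 and 5.4 give $\mathcal Y\simeq(\Pi(\rho_p)^{\rm ord})^{\oplus d}$. So $\Pi(\rho_p)^{\rm ord}$ has finite length, and by the Krull–Schmidt theorem it is independent of the auxiliary local choices. Theorem B now follows from Propositions 5.1 and 5.3.

Suppose finally that every $\rho_v$ is generic. In our normalization, the representation of [BH1, §3.3] is a direct sum indexed by the stable words $w$. The summand of $w$ has socle $X(w)$. Its constituents are the $X(ws_I)$, each taken once, where $I$ is orthogonal and every $I$-pair of $w$ consists of comparable letters.

The constituents with $I\neq\emptyset$ lie outside $\mathcal E$. Since $\Pi(\rho_p)^{\rm ord}$ is $\mathcal E$-closed, an isomorphism between the two socles extends to an embedding of the Breuil–Herzig representation into $\Pi(\rho_p)^{\rm ord}$. By Theorem B the two have the same length, so this embedding is an isomorphism. ∎

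## References

[AH] N. Abe, F. Herzig, "On the irreducibility of $p$-adic Banach principal series of $p$-adic reductive groups", arXiv:2303.13287.

[BeCh] J. Bellaïche, G. Chenevier, "Families of Galois representations and Selmer groups", Astérisque 324 (2009).

[BC] J. Bergdall, P. Chojecki, "Ordinary representations and companion points for U(3) in the indecomposable case", arXiv:1405.3026.

[BB] L. Berger, C. Breuil, "Sur quelques représentations potentiellement cristallines de $\mathrm{GL}_2(\mathbf Q_p)$", Astérisque 330 (2010).

[BD] C. Breuil, Y. Ding, "Higher $\mathcal L$-invariants for $\mathrm{GL}_3(\mathbf Q_p)$ and local-global compatibility", arXiv:1803.10498.

[BE] C. Breuil, M. Emerton, "Représentations $p$-adiques ordinaires de $\mathrm{GL}_2(\mathbf Q_p)$ et compatibilité local-global", Astérisque 331 (2010).

[BHS] C. Breuil, E. Hellmann, B. Schraen, "A local model for the trianguline variety and applications", Publ. Math. IHÉS 130 (2019).

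[BH1] C. Breuil, F. Herzig, "Ordinary representations of $G(\mathbf Q_p)$ and fundamental algebraic representations", Duke Math. J. 164 (2015).

[BH2] C. Breuil, F. Herzig, "Towards the finite slope part for $\mathrm{GL}_n$", arXiv:1806.02695.

[Car] A. Caraiani, "Monodromy and local-global compatibility for $l=p$", Algebra Number Theory 8 (2014).

[CW] W. Casselman, D. Wigner, "Continuous cohomology and a conjecture of Serre's", Invent. Math. 25 (1974).

[Din] Y. Ding, "Simple $\mathcal L$-invariants for $\mathrm{GL}_n$", arXiv:1807.10862.

[Eme1] M. Emerton, "On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms", Invent. Math. 164 (2006).

[Eme2] M. Emerton, "Ordinary parts of admissible representations of $p$-adic reductive groups I, II", Astérisque 331 (2010).

[Eme3] M. Emerton, "Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\mathbf Q}$", preprint (2011).

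[EGH] M. Emerton, T. Gee, F. Herzig, "Weight cycling and Serre-type conjectures for unitary groups", Duke Math. J. 162 (2013).

[Gab] P. Gabriel, "Des catégories abéliennes", Bull. Soc. Math. France 90 (1962).

[GS] R. Greenberg, G. Stevens, "$p$-adic $L$-functions and $p$-adic periods of modular forms", Invent. Math. 111 (1993).

[Hau1] J. Hauseux, "Extensions entre séries principales $p$-adiques et modulo $p$ de $G(F)$", J. Inst. Math. Jussieu 15 (2016).

[Hau2] J. Hauseux, "Sur une conjecture de Breuil–Herzig", arXiv:1405.6371.

[Hau3] J. Hauseux, "Parabolic induction and extensions", arXiv:1607.02031.

[He] Y. He, "Towards the $p$-adic Hodge parameters in semistable representations of $\mathrm{GL}_n(\mathbf Q_p)$", arXiv:2604.01846.

[Hey] C. Heyer, "The geometrical lemma for smooth representations in natural characteristic", preprint (2023).

[HMS] M. Hoff, S. D. Meier, M. Spieß, "On the right derived functors of ordinary parts", with an appendix joint with C. Heyer, arXiv:2508.14598.

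[Lab] J.-P. Labesse, "Changement de base CM et séries discrètes", in *On the stabilization of the trace formula*, International Press (2011).

[Pan] L. Pan, "The Fontaine–Mazur conjecture in the residually reducible case", arXiv:1901.07166.

[Pas] V. Paškūnas, "The image of Colmez's Montreal functor", Publ. Math. IHÉS 118 (2013).

[PT] V. Paškūnas, S.-N. Tung, "Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\mathbf Q_p)$", arXiv:2104.08948.

[Rog] J. Rogawski, *Automorphic representations of unitary groups in three variables*, Ann. of Math. Studies 123 (1990).
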